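# Arithmetic lattices in SU(2,1) have infinite congruence kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Serre's conjecture on the congruence subgroup problem for all arithmetic lattices in SU(2,1). The open case was that of lattices defined by division algebras, which include the fundamental groups of fake projective planes. The proof also covers the lattices in SU(n−1,1) whose algebra has all local invariants in {0, ±1/n}. We use p-adic uniformization to turn theta series modulo ℓ into noncongruence covers.

## 1. Introduction

Let $K/F$ be a CM extension of number fields. Let $D$ be a central simple $K$-algebra of degree $n\ge3$ with an involution $*$ of the second kind, and put $G=\mathrm{SU}(D,*)$. Fix a real place $\infty_1$ of $F$. Call $G$ *hyperbolic* if it has signature $(n-1,1)$ at $\infty_1$ and is compact at the other real places. Call it *definite* if it is compact at all real places.

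Up to commensurability, every arithmetic lattice in $\mathrm{SU}(n-1,1)$ is an arithmetic subgroup of a hyperbolic $G$. The *congruence kernel* $C(G)$ is the kernel of the map from the profinite completion of such a subgroup to its congruence completion. The rank one part of Serre's conjecture [Se, PR] predicts that $C(G)$ is infinite.

### Previous results

For $D=M_n(K)$ the conjecture follows from work of Kazhdan [Kaz], Shimura [Sh] and Borel–Wallach [BW]. They use theta series to find congruence subgroups with $b_1>0$.

For division algebras this method fails, because congruence subgroups have $b_1=0$ (Rogawski [Ro] for $n=3$; see Clozel [Cl2] for higher $n$). Kapovich [Kap] records the existence of noncongruence subgroups in these lattices as unknown. Boyer [Bo] has constructed torsion classes in the cohomology of such Shimura varieties. To my knowledge, however, $C(G)$ was not known to be infinite for any hyperbolic $G$ with $n\ge3$ and $D\not\cong M_n(K)$. Finiteness in a single such case would give a word hyperbolic group that is not residually finite, by Hill [Hi].

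### New results

**Theorem A.** *Every arithmetic lattice in $\mathrm{SU}(2,1)$ has infinite congruence kernel.*

Let $S(G)$ be the set of finite places of $F$ above which $D$ ramifies. These places split in $K$. Call $G$ *admissible* if all local invariants of $D$ lie in $\{0,\pm1/n\}$. This is automatic for $n=3$, so Theorem A follows from the next result. Write $q_v$ for the size of the residue field at $v$.

**Theorem B.** *Let $G$ be hyperbolic and admissible. Let $\ell$ be a prime dividing none of the numbers $q_v(q_v^n-1)$, $v\in S(G)$.*

1. *The space $\mathrm{Hom}_{\rm cts}(C(G),\mathbb F_\ell)$ is infinite-dimensional.*
2. *Let $w_0\notin S(G)$ be a finite place that splits in $K$ and does not divide $\ell$. There are a congruence subgroup $\Gamma$ and $c>0$ such that, for all large $m$,*
$$\dim H^1(\Gamma(w_0^m),\mathbb F_\ell)\ \ge\ c\,[\Gamma:\Gamma(w_0^m)]^{1/(n+1)}.$$

For Mumford's fake projective plane, Kato [Kat] shows that $K=\mathbb Q(\sqrt{-7})$ and $S(G)=\{2\}$. So Theorem B applies to it for every $\ell\ne2,7$.

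I do not treat non-admissible groups, which exist for $n\ge4$. Nor do I decide whether some noncongruence subgroup has $b_1>0$.

### Method

Kato's key idea, following Cherednik, Drinfeld, Rapoport–Zink and Varshavsky, is that one variety has both a complex and a $p$-adic uniformization. The two groups are related by changing invariants at $v$ and $\infty_1$.

On the $p$-adic side, invariant measures on $\mathbb P^{n-1}(F_v)$ give abelian covers. There are no nonzero invariant measures with values in $\mathbb Z$ (Robertson [Rob]). We construct them modulo $\ell$, from theta series on the definite group.

To reach algebras ramified at several places, we alternate this step with a second one. It passes from a hyperbolic group to a definite group through supersingular points. The alternation is modelled on Ribet's work on Shimura curves [Ri]. A related transfer of torsion classes between inner forms is studied by Calegari and Venkatesh [CV].

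## 2. The inductive statement

Fix a prime $\ell$ and put $k=\mathbb F_\ell$. Fix a finite place $w_0$ that splits in $K$ and has residue characteristic $p_0\neq\ell$. All our groups satisfy $w_0\notin S(G)$. Write $G_v=G(F_v)$, and write $\mathbb A_f$ for the finite adeles of $F$.

### 2.1 Cohomology

Let $U\subset G(\mathbb A_f)$ be a neat compact open subgroup.

- If $G$ is hyperbolic, put $i=1$ and $X_U=G(F)\backslash(\mathbb B^{n-1}\times G(\mathbb A_f))/U$. By strong approximation, $X_U=\Gamma_U\backslash\mathbb B^{n-1}$ with $\Gamma_U=G(F)\cap U$.
- If $G$ is definite, put $i=0$ and $X_U=G(F)\backslash G(\mathbb A_f)/U$.

For an abelian group $B$, put $H(G,B)=\varinjlim_U H^i(X_U,B)$, and let $H(G)=H(G,k)$. These are smooth $G(\mathbb A_f)$-modules. In the hyperbolic case $C(G)=\bigcap_U\widehat{\Gamma_U}$, so
$$H(G)=\mathrm{Hom}_{\rm cts}(C(G),k).\tag{1}$$

Let $J\subset G_{w_0}$ be an open pro-$p_0$ subgroup. For a smooth $k[J]$-module $N$, let $N^\flat$ be the kernel of averaging over $J$. This functor is exact and kills trivial modules. When using it, we take levels $U=U_0U^0$ with $U_0$ open and normal in $J$, and $U^0$ a level away from $w_0$.

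**Lemma 2.1.** *The map $H^i(X_U,k)^\flat\to(H(G)^U)^\flat$ is bijective.*

*Proof.* This is clear for $i=0$. For $i=1$, use the exact sequence
$$0\to H^1(U,k)\to H^1(X_U,k)\to H(G)^U\to H^2(U,k).$$
The group $J$ acts trivially on the continuous cohomology $H^j(U,k)=H^j(U^0,k)$. ∎

### 2.2 Local modules

Let $V$ be an $n$-dimensional vector space over $F_v$, where $v\nmid\ell$. Write $O$, $\varpi$, $q$ for the ring of integers, a uniformizer and the residue cardinality.

Let $M(V)$ be the $\mathbb Z$-span of the characteristic functions $1_L$ of the lattices $L\subset V$. Define $(t\phi)(x)=\phi(\varpi^{-1}x)$, so that $t1_L=1_{\varpi L}$. Put
$$\Theta(V)=(M(V)\otimes k)/(t-1),\qquad \sigma(V)=\ker\big(\Theta(V)\to k,\ \phi\mapsto\phi(0)\big).$$

**Lemma 2.2.**

(a) *$M(V)$ consists of all $O^\times$-invariant $\mathbb Z$-valued Schwartz functions on $V$.*

(b) *$\sigma(V)\cong C^\infty(\mathbb P(V),k)/k$.*

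(c) *Suppose $q^n\ne1$ in $k$. Then no nonzero linear form on $\sigma(V)$ is invariant under the stabilizer in $\mathrm{SL}(V)$ of a nonzero vector.*

(d) *Let $N$ be an abelian group with an endomorphism $\alpha$ such that $\alpha-1$ is injective. Let $r:M(V)\to N$ be additive with $rt=\alpha r$. Suppose $r$ is invariant under the stabilizer in $\mathrm{SL}(V)$ of a nonzero linear form. Then for each lattice $L$ there is a lattice $L'$ with $r(1_{L'})=q^n\alpha\, r(1_L)$.*

*Proof.* (a) For $x\notin L$ we have $O^\times x+L=(Ox+L)\setminus(\varpi Ox+L)$.

(b) Let $M_0\subset M(V)\otimes k$ consist of the functions vanishing at $0$. Summing over $t^{\mathbb Z}$ identifies $M_0/(t-1)$ with $C^\infty(\mathbb P(V),k)$. By the snake lemma, this maps onto $\sigma(V)$ with kernel spanned by $1_L-1_{\varpi L}$. That element is the constant function $1$.

(c) By (b), such a form is an invariant $k$-valued measure of total mass zero on $\mathbb P(V)$. Let the vector be $e_1$, and let $j\ge2$. The stabilizer contains all translations of the affine chart $\{x_j\ne0\}$. So on this chart the measure is a multiple of Haar measure.

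Choose $j'\notin\{1,j\}$. The diagonal matrix with entries $\varpi$ at $j$, $\varpi^{-1}$ at $j'$ and $1$ elsewhere fixes $e_1$. It scales Haar measure by $q^{\pm n}$, so the multiple is zero. The measure is therefore supported at $[e_1]$, and it vanishes because its mass is zero.

(d) Choose a basis of $L$ in which the linear form is a multiple of $x_n$. The value of $r$ on the lattice $\bigoplus\varpi^{a_j}Oe_j$ depends only on $a=a_1+\dots+a_{n-1}$ and $b=a_n$. Call it $r(a,b)$.

If $L_1/L_2\cong(O/\varpi)^2$, the characteristic functions of the $q+1$ intermediate lattices sum to $1_{L_1}+q1_{L_2}$. Applying this in the planes $\langle e_1,e_2\rangle$ and $\langle e_1,e_n\rangle$ gives
$$(q+1)\,r(a+1,b)=r(a,b)+q\,r(a+2,b),$$
$$r(a,b+1)+q\,r(a+1,b)=r(a,b)+q\,r(a+1,b+1).$$
So $\delta=r(a,b)-q\,r(a+1,b)$ is independent of $(a,b)$. Since $r(a+n-1,b+1)=\alpha r(a,b)$, we get $\delta=\alpha\delta$, so $\delta=0$. Hence $r(-1,1)=q^nr(n-1,1)=q^n\alpha\, r(0,0)$. ∎

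### 2.3 The statement

Call a finite place $v$ *good* if it splits in $K$ and $\ell\nmid q_v(q_v^n-1)$. If $v\notin S(G)$ splits as $\mathfrak q\bar{\mathfrak q}$, let $V_{\mathfrak q}$ be the simple $D_{\mathfrak q}$-module. Then $G_v=\mathrm{SL}(V_{\mathfrak q})$ and $V_{\bar{\mathfrak q}}=V_{\mathfrak q}^*$.

A *test set* for $G$ is a finite set $T$ of places of $K$ lying over distinct good places outside $S(G)\cup\{w_0\}$. Put
$$G_T=\prod_{\mathfrak q\in T}\mathrm{SL}(V_{\mathfrak q}),\qquad \sigma_T=\bigotimes_{\mathfrak q\in T}\sigma(V_{\mathfrak q})\ \subset\ \Theta_T=\bigotimes_{\mathfrak q\in T}\Theta(V_{\mathfrak q}).$$

**Proposition 2.3.** *Let $G$ be admissible, either definite or hyperbolic, with all places of $S(G)$ good. For every test set $T$ there are a subgroup $J$ and a $G_T$-equivariant linear map $f:\Theta_T\to H(G)^\flat$ that is nonzero on $\sigma_T$.*

We argue by induction on $|S(G)|$, using two standard facts (see [Cl1, §2]).

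First, $(D,*)$ is determined by its localizations. This is the Hasse principle for adjoint groups.

Second, local data that are almost everywhere quasi-split come from a global pair if $n$ is odd. If $n$ is even, they do so exactly when a sum of local terms in $\mathbb Z/2$ vanishes. Passing between signatures $(n,0)$ and $(n-1,1)$ changes this sum by $1$. So does passing between invariants $\pm1/n$ and $0$ at a split place.

Thus each $v\in S(G)$ determines a group $G'$, the *switch of $G$ at $v$*. It is split at $v$ and agrees with $G$ outside $\{v,\infty_1\}$. It is definite if $G$ is hyperbolic, and hyperbolic if $G$ is definite.

Sections 3 and 5 deduce the proposition for $G$ from the proposition for $G'$. Section 6 treats the case $S(G)=\emptyset$.

## 3. From a definite group to a hyperbolic group

Let $G$ be hyperbolic, let $v\in S(G)$, and let $I$ be the switch of $G$ at $v$. Assume Proposition 2.3 for $I$.

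The group $G_v$ is compact. Let $\Omega$ be Drinfeld's space for $I_v$, the complement of the $F_v$-rational hyperplanes in $\mathbb P^{n-1}$. These hyperplanes are parametrized by $\mathbb P(V_{\mathfrak q})$ for one of the two places $\mathfrak q\mid v$. Put $\Lambda=\Lambda_{U^v}=I(F)\cap U^v$. For small $U^v$, this is a cocompact lattice in $I_v$ that acts freely on $\Omega$.

We use Varshavsky's theorem [Va, Main Theorem (a)]. Let $\tilde G,\tilde I$ be the similitude groups, and let $\mathfrak p\mid v$ be the place where $D$ has invariant $1/n$. The theorem identifies the Shimura variety of $\tilde G$ of level $O_{D_{\mathfrak p}}^\times\times\mathcal S$, as an analytic space over $F_v$, with
$$\tilde I(F)\backslash\Big((\Omega\hat\otimes\widehat{F_v^{\rm nr}})\times\big(F_v^\times\times\tilde I(\mathbb A_f^v)\big)/\mathcal S\Big).$$
The identification is compatible with changes of $\mathcal S$ and with Hecke translations.

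Take the neutral geometric components, choosing the identification $G(\mathbb A_f^v)=I(\mathbb A_f^v)$ accordingly. They are quotients of the ball and of $\Omega$ by groups of similitudes $\gamma$ whose reduced norms are units of $K$.

By Chevalley's theorem on units [Ch], for small $\mathcal S$ we have $\mathrm{Nrd}\,\gamma=z^n$, with $z\in O_F^\times$ as close to $1$ outside $v$ as we wish. Then $\gamma/z$ is special unitary. So the two connected towers are cofinal with $(X_{G_vU^v})$ and $(\Lambda_{U^v}\backslash\Omega_{\mathbb C_p})$. Comparison with étale cohomology gives a $G(\mathbb A_f^v)$-equivariant isomorphism
$$\varinjlim H^1(X_{G_vU^v},k)\cong\varinjlim H^1_{\text{ét}}(\Lambda_{U^v}\backslash\Omega_{\mathbb C_p},k).\tag{2}$$

By Schneider–Stuhler [SS] (see also [Da] for the Galois action) and Lemma 2.2(b),
$$H^1_{\text{ét}}(\Omega_{\mathbb C_p},k)=\mathrm{Hom}(\sigma(V_{\mathfrak q}),k)(-1).$$
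The spectral sequence of the covering therefore gives a Galois-equivariant exact sequence
$$0\to H^1(\Lambda,k)\to H^1_{\text{ét}}(\Lambda\backslash\Omega_{\mathbb C_p},k)\to\mathrm{Hom}_\Lambda(\sigma(V_{\mathfrak q}),k)(-1)\to H^2(\Lambda,k).$$

A fixed geometric Frobenius element of $F_v$ acts by $1$ on the outer terms and by $q_v\ne1$ on the Hom term. So the last map is zero, and the $q_v$-eigenspace in $H^1_{\text{ét}}$ maps isomorphically onto the Hom term. This splitting commutes with the Hecke translations of the tower $(\Lambda\backslash\Omega)$, since they are defined over $F_v$.

Strong approximation gives $H(I)^{U^v}=C^\infty(\Lambda\backslash I_v,k)$. By Frobenius reciprocity and (2), we obtain an equivariant injection
$$\varinjlim\mathrm{Hom}_{I_v}\big(\sigma(V_{\mathfrak q}),H(I)^{U^v}\big)\hookrightarrow\varinjlim H^1(X_{G_vU^v},k).$$
By Lemma 2.1, the $\flat$-part of the left side embeds in $H(G)^\flat$.

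Now let $T$ be a test set for $G$. Take $f$ as in Proposition 2.3 for $I$ and $T\cup\{\mathfrak q\}$. Then $y\mapsto f(\,\cdot\otimes y)|_{\sigma(V_{\mathfrak q})}$ gives the required map $\Theta_T\to H(G)^\flat$. ∎

## 4. A curve in the special fibre

In this section $G$ is hyperbolic, and $v\notin S(G)$ is a good place of residue characteristic $p$. Let $\mathfrak p$ be either place above $v$. Fix a lattice $L_0\subset V_{\mathfrak p}$, and let $U(m)\subset\mathrm{SL}(L_0)$ be the principal congruence subgroup of level $\varpi^m$. Put $X_m=X_{U(m)U^v}$ with $U^v$ small, and put $\mathbb P_m=U(m)\backslash\mathbb P(V_{\bar{\mathfrak p}})$.

Let $\breve F$ be the completed maximal unramified extension of $F_v$. Let $\bar O$ be the ring of integers of an algebraic closure $\bar E$ of $\breve F$.

**Proposition 4.1.** *For a suitable identification $\mathbb C\cong\bar E$, there are normal models $\mathcal X_m$ of $X_m$ over $\bar O$ and projective curves $Z_m$ in their special fibres. The action of $G(\mathbb A_f)$ extends to both towers, indexed by $m$ and $U^v$. Moreover:*

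(a) *For any lattice $L\subset V_{\mathfrak p}$ and finite abelian $\ell$-group $B$, every class in $H^1(X_{\mathrm{SL}(L)U^v},B)$ extends to $\mathcal X_m$, for $m$ large in terms of $L$.*

(b) *Restriction $H^1(\mathcal X_m,k)\to H^1(Z_m,k)$ is injective.*

(c) *$Z_0$ is smooth and connected. The curve $Z_m$ is a union of connected curves $Y_{e,m}$, $e\in\mathbb P_m$, each surjecting onto $Z_0$. The labels are compatible with $m$ and preserved by $G(\mathbb A_f^v)$. There is a nonempty finite set $\Sigma\subset Z_0$ such that each point of $\Sigma$ has exactly one preimage in $Z_m$. Distinct curves $Y_{e,m}$ meet exactly in these preimages.*

(d) *For $0\ne e\in V_{\bar{\mathfrak p}}$, the stabilizer of $e$ in $G_v$ acts trivially on the tower $(Y_{e,m})_m$.*

(e) *$G(\mathbb A_f^v)$ acts on $\Sigma_\infty=\varprojlim_{U^v}\Sigma$. For each $x\in\Sigma_\infty$ there is a definite pair $(D_x,*)$ with invariant $1/n$ at $\mathfrak p$. It is $K$-linearly isomorphic to $(D,*)$ over $\mathbb A_f^v$, in such a way that $\mathrm{SU}(D_x,*)(F)$ fixes $x$.*

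The underlying geometry is that of Harris–Taylor [HT]. We give the proof because we make no assumption at the other places above $p$. Below, $E$ denotes a sufficiently large finite extension of $\breve F$.

**Step 1: the abelian scheme.** The usual PEL construction [HT, I.7] gives a polarized abelian scheme $A$ over $X_0$. It has $H_1(A,\mathbb Q)=D$ and an action of an order of $D^{\rm op}$ containing $O_K$. The polarization induces $*$ on $\mathrm{End}_{D^{\rm op}}(D)=D$. We take the order maximal at $v$ and the polarization principal at $v$.

One embedding $\tau_1$ of $K$ above $\infty_1$ occurs in $\mathrm{Lie}\,A$ with multiplicity $n$. Above every other real place, one embedding occurs with multiplicity $n^2$ and its conjugate does not occur. We can choose which occurs by scaling the alternating form by an element of $F^\times$.

Identify $\mathbb C$ with $\bar E$ so that $\tau_1$ becomes $K\to K_{\mathfrak p}=F_v$. Arrange that no other embedding inducing $\mathfrak p$ occurs in $\mathrm{Lie}\,A$. Then $A[\mathfrak p^\infty]=\mathcal G^n$, where $\mathcal G$ is a one-dimensional $\varpi$-divisible $O$-module of height $n$. We may take its Tate module to be $L_0$. The group $A[\bar{\mathfrak p}^\infty]$ is dual to $A[\mathfrak p^\infty]$. Put $A'=\prod_{u\mid p,\,u\ne v}A[u^\infty]$.

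**Step 2: the smooth model.** Let $\mathcal M$ be the moduli scheme over $O_{\breve F}$ of abelian schemes with such an action, a polarization of the same degree, and a level $N$ structure. Here $N\ge3$ is prime to $p$. At $p$ we require only that the polarization be principal at $v$, and that $\mathrm{Lie}\,\mathcal G$ be a line bundle on which $O$ acts through the structure map.

The scheme $\mathcal M$ is finite over a Siegel moduli scheme. The variety $X_0$ is a finite étale cover of a component of $\mathcal M_{\bar E}$, defined by level structure away from $v$. Let $\mathcal X_m$ be the normalization of $\mathcal M_{O_E}$ in $X_m$. The models over $\bar O$ are the limits over $E$.

By Serre–Tate theory and [Dr, §4], the completed local ring of $\mathcal M$ at a closed point of its special fibre is $R'[[t_1,\dots,t_{n-1}]]$. Here $R'$ is the deformation ring of $A'$ with its structures, and the $t_j$ are the deformation parameters of $\mathcal G$.

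The closure of our component has dimension $n$. Its formal branches therefore come from quotient domains of $R'$ that are finite and flat over $O_{\breve F}$. On each normalized branch, $A'$ is pulled back from a finite extension of $O_{\breve F}$. So any given level structure away from $v$ becomes constant there after enlarging $E$.

It follows that the completed local rings of $\mathcal X_0$ above this point are $O_E[[t_1,\dots,t_{n-1}]]$. Over them, $\mathcal G$ is the universal deformation and $A'$ is constant. By quasi-compactness, one $E$ works at all points. Thus $\mathcal X_0$ is smooth, and its transition maps in $U^v$ are finite étale.

The same description gives the following criterion.

(†) *Two points of $X_0(\bar E)$ with good reduction have the same specialization if there is an isomorphism of their reductions in $\mathcal M$ that lifts to the groups $A'$ and matches the level structures away from $v$.*

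Indeed, two such points have the same $R'$-coordinate. So they lie on one disc, on which these level structures are constant.

**Step 3: the Hecke action and (a).** The scheme $\mathcal X_m$ maps to the finite flat $\mathcal X_0$-scheme $\mathcal D_m$ of Drinfeld level structures
$$\varphi:\varpi^{-m}L_0/L_0\to\mathcal G[\varpi^m].$$

A Hecke translate of $A$ is the quotient of $A$ by a finite subgroup on the generic fibre. At sufficiently deep level, this subgroup has finite flat closure. Away from $v$ this holds because it is constant on completed local rings. At $v$ it holds by [Dr, §4] and duality. So the translation extends to a map to $\mathcal M$, and hence to the normalizations. In the same way, $\mathcal X_m$ maps, for large $m$, to the smooth model attached to any lattice $L$.

An abelian $\ell$-cover of the generic fibre of a smooth model is tamely ramified along the special fibre. By Abhyankar's lemma and purity, it extends to an étale cover after enlarging $E$. This proves (a).

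**Step 4: proof of (b).** Let $Y^{(h)}$ be the locus in the special fibre of $\mathcal X_0$ where the connected part of $\mathcal G$ has height at least $h$. By Step 2, it is smooth of dimension $n-h$. Inside it, $Y^{(h+1)}$ is the zero locus of a Hasse invariant $\mathrm{Ha}_h$. This is a section of $\omega^{q^h-1}$, where $\omega=(\mathrm{Lie}\,\mathcal G)^{-1}$ (see [HT, II.1, III.4]). Put $Z_0=Y^{(n-1)}$ and $\Sigma=Y^{(n)}$. Let $Z_m$ be the reduced preimage of $Z_0$ in $\mathcal X_m$.

The determinant of each $K$-eigenspace of $H_1^{\rm dR}(A/X_0)$ is trivial, since it has a regular connection with trivial monodromy. Using the polarization, we see that the Hodge line bundle $\mathcal H$ of $A$ is $\omega^{2n}$ on $X_0$. The same holds on the special fibre, because $\mathcal X_0$ is smooth.

We claim that $\mathcal X_0$ is open in a projective $O_E$-scheme $\mathcal X^*$ on which $\mathcal H$ is ample, and that $\mathrm{Ha}_1$ extends to its special fibre with zero locus $Y^{(2)}$.

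Suppose $A$ degenerates over a discrete valuation ring. The rational character group of the toric part is then a nonzero $D$-module. So every embedding of $K$ occurs in $\mathrm{Lie}\,A$ with multiplicity at least $n\cdot\mathrm{ind}(D)$. This forces $F=\mathbb Q$ and $D=M_n(K)$. In all other cases $\mathcal X_0$ is proper, and we take $\mathcal X^*=\mathcal X_0$.

In the remaining case, $\mathcal X_0$ is a component of the usual model at hyperspecial level. We take its minimal compactification [Lan, §7.2.4], whose special fibre is normal with finite boundary. So $\mathrm{Ha}_1$ extends. The locus $Y^{(2)}$ is proper, because a toric part forces $\mathcal G$ to be ordinary. The zero locus of $\mathrm{Ha}_1$ has no isolated points, so it equals $Y^{(2)}$. This proves the claim.

By Serre vanishing, suitable powers of $\mathrm{Ha}_1,\dots,\mathrm{Ha}_{n-2}$ lift to sections $s_1,\dots,s_{n-2}$ of a very ample power of $\mathcal H$ on $\mathcal X^*$. They cut out $Z_0$ set-theoretically in the special fibre.

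Let $\mathcal Y\to\mathcal X_m$ be a finite étale cover with geometrically connected generic fibre. Let $\mathcal Y^*$ be the normalization of $\mathcal X^*$ in $\mathcal Y$, and let $\mathcal C\subset\mathcal Y^*$ be the common zero locus of the $s_j$.

The generic fibre of $\mathcal C$ is an intersection of $n-2$ ample divisors in an irreducible projective variety of dimension $n-1$. It is therefore nonempty and connected [Laz, §3.3]. Every component of $\mathcal C$ has dimension at least $2$, while its special fibre has dimension $1$. So every component meets the generic fibre, and $\mathcal C$ is connected.

Since $\mathcal C$ is proper over the complete ring $O_E$, its special fibre is connected too. That fibre is the preimage of $Z_m$ in $\mathcal Y$. This proves (b). It also shows that $Z_0$ is connected. Finally, $\Sigma\neq\emptyset$ because $\omega$ is ample on $Z_0$.

**Step 5: proof of (c) and (d).** We first show that $\mathcal X_m\to\mathcal D_m$ is bijective above each closed point $x\in Z_0$. Let $h\ge n-1\ge2$ be the height of the connected part of $\mathcal G_x$. Let $Q\subset\mathrm{GL}_n(O/\varpi^m)$ be the subgroup acting trivially on the étale quotient. It is the semidirect product of $\mathrm{GL}_h$ and the additive group of $h\times(n-h)$ matrices.

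Drinfeld's deformation rings with level structure are regular local rings [Dr, §4]. So the monodromy of $\mathcal G[\varpi^m]$ on the deformation disc over $\breve F$ is $Q$. The geometric monodromy is normal in $Q$ and lies in $\mathrm{SL}_n$.

Strauch [St] proves that the geometric monodromy on the Lubin–Tate disc of height $h$ is $\mathrm{SL}_h(O/\varpi^m)$. Restricting to split deformations shows that our geometric monodromy contains this group. Its normal closure in $Q$ is $Q\cap\mathrm{SL}_n$, since $h\geq2$. The map on fibres above $x$ is thus
$$(Q\cap\mathrm{SL}_n)\backslash\mathrm{SL}_n(O/\varpi^m)\to Q\backslash\mathrm{GL}_n(O/\varpi^m),$$
which is bijective.

So, up to a universal homeomorphism, we may view $Z_m$ inside $\mathcal D_m$. A point $e\in\mathbb P_m$ determines a corank one summand $\ker e\subset\varpi^{-m}L_0/L_0$. Let $Y_{e,m}$ be the reduced locus where $\varphi$ kills $\ker e$.

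By [Dr, §4], the values of $\varphi$ on a basis of $\ker e$ form part of a regular system of parameters in the deformation ring. So $Y_{e,m}$ is a smooth curve, finite over $Z_0$. Above $\Sigma$ the only level structure is $\varphi=0$. Elsewhere on $Z_m$, $\ker\varphi$ is a corank one summand. Each component of $Y_{e,m}$ surjects onto $Z_0$, and so contains the unique point above each point of $\Sigma$. This proves (c).

For (d), let $g$ fix $e$, and choose $r$ with $L_0\subset\varpi^{-r}gL_0$. At a closed point of $Y_{e,m}$, with $m$ large, translation by $g$ replaces $\mathcal G$ by $\mathcal G/C$. Here $C$ is the subgroup scheme defined by $\varphi(\varpi^{-r}gL_0/L_0)$.

The element $g$ has determinant $1$ on $\ker e$ and acts trivially on $V_{\mathfrak p}/\ker e$. So the connected and étale parts of $C$ have orders $q^{r(n-1)}$ and $q^r$. A one-dimensional formal group over a field has only one subgroup scheme of each $p$-power order. Hence $C=\mathcal G[\varpi^r]$.

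The resulting isomorphism $\mathcal G/C\cong\mathcal G$ preserves the level structure, since $\varphi$ factors through $e$. Nothing changes away from $v$. By (†) and the bijectivity above, $g$ fixes every closed point of the tower of reduced curves $Y_{e,m}$. This proves (d).

**Step 6: proof of (e).** The set $\Sigma$ is defined by an isogeny-invariant condition, so $G(\mathbb A_f^v)$ acts on $\Sigma_\infty$. Lift $x$ to an $\bar O$-point of the tower $(\mathcal X_0)_{U^v}$. Let $A$ be its abelian scheme and $\bar A$ the reduction. Put $D_x=\mathrm{End}^0_{D^{\rm op}}(\bar A)$, with the Rosati involution, which is positive.

The Hodge filtration of $A'$ is a sum of full $K$-eigenspaces. By Grothendieck–Messing theory, every $K$-linear quasi-endomorphism of $\bar A'$ therefore lifts to $A'$. In particular the slope projectors lift. At a given place of $K$, the resulting summands all have the same ratio of dimension to height, so there is only one slope. There is also only one slope at each of $\mathfrak p,\bar{\mathfrak p}$, since $\mathcal G_x$ is connected.

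Let $\pi$ be the Frobenius of a model of $\bar A$ over a finite field, and put $d=\dim_KK[\pi]$. By the previous paragraph, $\pi^d/N_{K[\pi]/K}(\pi)$ has absolute value $1$ at every place. It is thus a root of unity, and a power of $\pi$ lies in $K$.

Tate's theorem and the level structure now give $D_x\otimes F_u\cong D\otimes F_u$ for $u\nmid p$. In particular $\dim_KD_x=n^2$. For $u\mid p$ with $u\ne v$, lifting to $A'$ gives an injection $D_x\otimes F_u\to D\otimes F_u$. At $\mathfrak p$ we have an injection of $D_x\otimes_K K_{\mathfrak p}$ into $\mathrm{End}^0_O(\mathcal G_x)$, the division algebra of invariant $1/n$. By dimension, these injections are isomorphisms. Those away from $v$ respect the involutions.

Let $\gamma\in\mathrm{SU}(D_x,*)(F)$. It has reduced norm $1$, so it is an automorphism of $\mathcal G_x$. It therefore gives an isomorphism, as in (†), between the reductions of our lift and of its translate by $\gamma\in G(\mathbb A_f^v)$. So $\gamma$ fixes $x$. ∎

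## 5. From a hyperbolic group to a definite group

Let $I$ be definite, let $v\in S(I)$, and let $G$ be the switch of $I$ at $v$. Assume Proposition 2.3 for $G$. Let $\mathfrak p\mid v$ be the place where the algebra of $I$ has invariant $1/n$. We apply Section 4 to $G$ at $\mathfrak p$, and write $\sigma=\sigma(V_{\bar{\mathfrak p}})$.

Given a test set $T$ for $I$, take
$$f:\Theta(V_{\bar{\mathfrak p}})\otimes\Theta_T\to H(G)^\flat$$
nonzero on $\sigma\otimes\sigma_T$. In this section, limits are over both $m$ and $U^v$.

By normality, $\varinjlim H^1(\mathcal X_m,k)$ is a submodule of $H(G)$. Each $f(1_L\otimes y)$ is fixed by the stabilizer of a lattice. By Lemma 2.1 and Proposition 4.1(a), it lies in this submodule. So by Proposition 4.1(b), we may regard $f$ as a map into $\varinjlim H^1(Z_m,k)$.

For $0\neq e\in V_{\bar{\mathfrak p}}$, restriction to $\varinjlim H^1(Y_{e,m},k)$ is invariant under the stabilizer of $e$, by Proposition 4.1(d). By Lemma 2.2(c), it kills $f(\sigma\otimes\Theta_T)$. Since $\mathbb P(V_{\bar{\mathfrak p}})$ is compact, each class in $f(\sigma\otimes\Theta_T)$ vanishes on all the curves $Y_{e,m}$ at some finite level.

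Proposition 4.1(c) gives an exact sequence of sheaves on $Z_m$:
$$0\to k\to\bigoplus_{e\in\mathbb P_m}k_{Y_{e,m}}\to\bigoplus_{x\in\Sigma}(k^{\mathbb P_m}/k)_x\to0.$$
The curves $Y_{e,m}$ are connected. So the classes that vanish on all of them form the space $(k^{\mathbb P_m}/k)\otimes(k^\Sigma/k)$.

In the limit, this space is $\sigma\otimes(C^\infty(\Sigma_\infty,k)/k)$, with $G(\mathbb A_f^v)$ acting on the second factor. Its $\flat$-part is $\sigma\otimes C^\infty(\Sigma_\infty,k)^\flat$.

Choose $s\in\sigma$ with $f(s\otimes\sigma_T)\ne0$. Composing $f(s\otimes\cdot\,)$ with a suitable linear form on $\sigma$ gives a $G_T$-map
$$f':\Theta_T\to C^\infty(\Sigma_\infty,k)^\flat$$
that is nonzero on $\sigma_T$. Choose $x\in\Sigma_\infty$ at which some element of $f'(\sigma_T)$ is nonzero.

By the Hasse principle, the pair $(D_x,*)$ of Proposition 4.1(e) is the pair defining $I$. So $\phi\mapsto(g\mapsto\phi(xg^v))$ is an $I(\mathbb A_f^v)$-equivariant map $C^\infty(\Sigma_\infty,k)\to H(I)$. The identification of the two adelic groups is $K$-linear, so it preserves the modules $V_{\mathfrak q}$. Composing this map with $f'$ proves Proposition 2.3 for $I$. ∎

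## 6. The base case: theta series modulo ℓ

Let $D=M_n(K)$, with $G$ definite or hyperbolic, and let $T$ be a test set. Write $\mathrm U(1)$ for the centre of $\mathrm U(D,*)$.

### 6.1 The input in characteristic zero

We use the following known fact.

*There are a Weil representation $\mathcal W$ of $\mathrm U(D,*)(\mathbb A_f)$ and an automorphic character $\chi_0$ of $\mathrm U(1)$ with this property. For every automorphic character $\nu$ of $\mathrm U(1)$ of finite order, there is a nonzero $G(\mathbb A_f)$-map $\theta:\mathcal W\to H(G,\mathbb C)$ such that $\theta\circ\mathcal W(z)=\chi_0\nu(z)\,\theta$ for all $z\in \mathrm U(1)(\mathbb A_f)$.*

Here $\mathcal W$ is attached to an additive character and to a unitary Hecke character $\mu$ of $K$ extending the quadratic character of $K/F$.

In the hyperbolic case, this follows from [Liu, Theorem 1.1 and Proposition 4.13], with $\chi_0=1$. For suitable $\mathcal W$ and every $\nu$, the $\nu$-coinvariants of $\mathcal W$ are nonzero and occur in $H^1$ of the unitary Shimura variety. We restrict to the neutral component. The restriction is nonzero because the unitary group permutes the components transitively.

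In the definite case, use the Gaussian at infinity, and let $\chi_0$ have the archimedean type of the Gaussian. Let $\theta$ be the theta lift of $\chi=\chi_0\nu$. Since $n\ge3$, the Rallis inner product formula holds in its convergent range [Li, §2]:
$$\|\theta(\phi)\|^2=c\prod_u\int_{\mathrm U(1)(F_u)}\langle \mathcal W_u(z)\phi_u,\phi_u\rangle\,\chi_u(z)^{-1}\,dz,\qquad c>0.$$
The product converges absolutely. At a finite place the hermitian space is isotropic, so every character of $\mathrm U(1)(F_u)$ occurs, and the local factor is nonzero for suitable $\phi_u$. So the lift is nonzero. After translating $\phi$, it is nonzero on $G(\mathbb A_f)$.

At a split place $\mathfrak q$, the local Weil representation is the Schwartz space of $V_{\mathfrak q}$, with action
$$(g\phi)(x)=\eta(\det g)\,|\det g|^{-1/2}\phi(g^{-1}x),\qquad\eta=\mu_{\mathfrak q}^{\pm1}.$$
The models for $\mathfrak q$ and $\bar{\mathfrak q}$ are related by the Fourier transform. Thus $\theta$ transforms under the scalings $\phi\mapsto\phi(z^{-1}\cdot)$ by the character
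$$\xi_{\mathfrak q}=(\chi_0\nu)_{\mathfrak q}\,\eta^{-n}\,|\cdot|^{n/2}.$$
Put $\alpha_{\mathfrak q}=\xi_{\mathfrak q}(\varpi)$. Its complex absolute value is $q^{-n/2}$.

The number $\alpha_{\mathfrak q}$ is algebraic, and it is a unit away from the residue characteristic of $\mathfrak q$. To see this, evaluate the Hecke characters $\mu$ and $z\mapsto\chi_0(z/\bar z)$ on a generator of a power of $\mathfrak q$. Their archimedean components have the form $(z/|z|)^m$.

Fix a place $\mathfrak l\mid\ell$ of $\bar{\mathbb Q}$. By the Grunwald–Wang theorem, we may prescribe finitely many local components of $\nu$ at split places. We choose $\nu$ so that
$$\xi_{\mathfrak q}\text{ is unramified and }\alpha_{\mathfrak q}\equiv1\pmod{\mathfrak l}\qquad\text{for all }\mathfrak q\in T.$$

The group $G_{w_0}$ acts nontrivially on the image of $\theta$. Indeed, the $\mathrm{SL}_n$-invariant distributions on $F_{w_0}^n$ are spanned by the Dirac mass and Haar measure. Their $t$-eigenvalues are $1$ and $q_{w_0}^{-n}$, and neither has absolute value $q_{w_0}^{-n/2}$.

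Since $G_{w_0}$ is generated by its open pro-$p_0$ subgroups, some such subgroup $J$ acts nontrivially on the image. So we can find $\phi_T\otimes\phi^T$ with nonzero image such that $\phi^T$ has average zero over $J$. Averaging $\phi_T$ over the local units does not change its image.

Put $M_T=\bigotimes_{\mathfrak q\in T} M(V_{\mathfrak q})$. By Lemma 2.2(a), we have obtained a nonzero $G_T$-map
$$\tilde f=\theta(\,\cdot\otimes\phi^T):M_T\to H(G,\mathbb C),\qquad \tilde f\,t_{\mathfrak q}=\alpha_{\mathfrak q}\tilde f,$$
whose values have average zero over $J$.

### 6.2 Reduction modulo ℓ

Put $R=\mathbb Z[\alpha_{\mathfrak q}^{\pm1}:\mathfrak q\in T]$. Reduction modulo $\mathfrak l$ gives a homomorphism $R\to k$ sending each $\alpha_{\mathfrak q}$ to $1$.

The tuples of lattices $(L_{\mathfrak q})_{\mathfrak q\in T}$ form finitely many orbits under $G_T$ and homotheties. Let $y_1,\dots,y_r\in M_T$ be the characteristic functions of representatives. Each $\tilde f(y_j)$ comes from a class in
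$$H^i(X_{U_j},\mathbb C)=\mathrm{Hom}(H_i(X_{U_j},\mathbb Z),\mathbb C),$$
where the $T$-component of $U_j$ is the full stabilizer of the corresponding lattices.

Let $B\subset\mathbb C$ be the $R$-module generated by the images of these $r$ homomorphisms. It is finitely generated, torsion-free and nonzero, and $\tilde f$ takes values in $H(G,B)\subset H(G,\mathbb C)$. By Nakayama's lemma, there is a nonzero $R$-linear map $\rho:B\to k$. Composing with $\rho$ gives a $G_T$-map
$$f:\Theta_T\to H(G)^\flat.$$

By construction, some $\rho\tilde f(y_j)$ is nonzero in $H^i(X_{U_j},k)^\flat$. So $f\ne0$, by Lemma 2.1.

### 6.3 Nonvanishing on $\sigma_T$

It suffices to prove the following form of Ihara's lemma, and to apply it at each place of $T$ in turn.

**Lemma 6.1.** *Let $\mathfrak p\in T$ lie over $v$, and let $y\in\Theta_{T\setminus\{\mathfrak p\}}$. If $f(\,\cdot\otimes y)$ is nonzero on $\Theta(V_{\mathfrak p})$, then it is nonzero on $\sigma(V_{\mathfrak p})$.*

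*Proof.* Suppose not. Then $c=f(1_L\otimes y)$ is nonzero and independent of $L$.

If $G$ is definite, $c$ is a $G_v$-invariant function. It is constant by strong approximation. This contradicts $0\ne c\in H(G)^\flat$.

Now let $G$ be hyperbolic, and apply Section 4 at $\mathfrak p$. Lift $y$ to $\tilde y\in M_{T\setminus\{\mathfrak p\}}$. For a fixed small $U^v$, each $\tilde f(1_L\otimes\tilde y)$ lies in $H^1(X_{\mathrm{SL}(L)U^v},B)$. Let $\hat B=\varprojlim B/\ell^jB$, a free $\mathbb Z_\ell$-module of finite rank.

Fix $0\ne e\in V_{\bar{\mathfrak p}}=V_{\mathfrak p}^*$. By Proposition 4.1(a), we can extend these classes to the models and restrict them to the curves $Y_{e,m}$. This gives an additive map
$$r:M(V_{\mathfrak p})\to\varinjlim_m\mathrm{Hom}_{\rm cts}(\pi_1(Y_{e,m}),\hat B),\qquad rt=\alpha_{\mathfrak p}r.$$
It is invariant under the stabilizer of $e$, by Proposition 4.1(d).

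The target is torsion-free. The element $\alpha_{\mathfrak p}-1$ is a nonzero algebraic number, so it divides a nonzero integer in $R$ and acts injectively on the target. Lemma 2.2(d) gives a lattice $L'$ with $r(1_{L'})=q^n\alpha_{\mathfrak p}\,r(1_{L_0})$.

Applying $\rho$, we find that $(q^n-1)c$ vanishes on $Y_{e,m}$ for large $m$. Since $v$ is good, $c$ vanishes there too. Here $c$ is viewed in $H^1(X_0,k)^\flat$, by Lemma 2.1.

But $c$ is nonzero on $Z_0$ by Proposition 4.1(b), so it defines a connected étale cover of $Z_0$ of degree $\ell$. The map $Y_{e,m}\to Z_0$ cannot factor through this cover, because it has only one point above each point of $\Sigma$. This is a contradiction. ∎

This completes the proof of Proposition 2.3.

## 7. Proof of Theorem B

Apply Proposition 2.3 with $T=\emptyset$. It shows that $G_{w_0}\cong\mathrm{SL}_n(F_{w_0})$ acts nontrivially on $H(G)$. We now use $O,\varpi,q,U(m)$ for the objects at $w_0$, and extend scalars to $\bar k$.

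Let $N\cong F_{w_0}^{n-1}$ be the group of unipotent matrices whose off-diagonal entries lie in the first row. The conjugates of $N(O)$ generate $G_{w_0}$. So there is a nonzero vector $x\in H(G)\otimes\bar k$ on which $N(O)$ acts by a nontrivial character. It is fixed by some $U(m_0)U^0$, with $U^0$ small.

Let $a=\mathrm{diag}(\varpi^{n-1},\varpi^{-1},\dots,\varpi^{-1})$, and let $m\ge m_0+nj$. The vector $a^jx$ is fixed by $U(m)U^0$, and $N(\varpi^{nj}O)$ acts on it nontrivially. So the space of $U(m)U^0$-invariants contains a character of $N(O)$ that is nontrivial on $N(\varpi^{nj}O)$. It then contains the whole $\mathrm{SL}_{n-1}(O)$-orbit of this character, which has at least $q^{(n-1)nj}$ elements.

The corresponding eigenvectors have average zero over the upper triangular pro-$p_0$ Iwahori subgroup. Apply Lemma 2.1 with this subgroup as $J$. For all large $m$ we get
$$\dim H^1(\Gamma_{U(m)U^0},k)\ \ge\ \dim\big(H(G)^{U(m)U^0}\big)^\flat\ \ge\ c\,q^{(n-1)m},\qquad c>0.$$

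By (1), this proves part 1. For part 2, take $\Gamma=\Gamma_{U(0)U^0}$ and note that $[\Gamma:\Gamma(w_0^m)]\le q^{(n^2-1)m}$. Theorem A is the case $n=3$. ∎
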